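\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Grad}{grad}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\vskw}{vskw}
\DeclareMathOperator{\supp}{supp}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Th}{\mathcal{T}_h}
\newcommand{\Rig}{\mathsf{R}}

\title[Exact sequences on generic tetrahedral meshes]{Discrete Elasticity and Stokes Exact Sequences on Generic Tetrahedral Meshes}
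\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a generic tetrahedral mesh, with no splitting, enrichment or supersmoothness, the divergence maps conforming symmetric stresses of degree $k\ge2$, and continuous velocities of degree $k\ge 4$, onto all piecewise polynomials of degree $k-1$. This gives exact discrete elasticity and Stokes sequences on almost every tetrahedral mesh. Moreover, every shape-regular family becomes uniformly inf-sup stable for both pairs after an arbitrarily small relative displacement of its vertices. If two layers of elements along the boundary are split, the domain can be kept fixed and essential boundary conditions can be imposed. In particular, the Scott-Vogelius theorem holds generically in three dimensions with the same degree, four, as in the plane.
\end{abstract}

\maketitle

\section{Introduction}

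Mixed methods for linear elasticity and for incompressible flow are governed by the elasticity complex and the Stokes complex,
\begin{align}
&\Rig\xrightarrow{\subset}H^1\otimes\bV\xrightarrow{\varepsilon}H(\inc)\xrightarrow{\inc}H(\Div,\bS)\xrightarrow{\Div}L^2\otimes\bV\to0,\label{eq:ela}\\
&\bR\xrightarrow{\subset}H^1\xrightarrow{\Grad}H(\Grad\curl)\xrightarrow{\curl}H^1\otimes\bV\xrightarrow{\Div}L^2\to0.\label{eq:sto}
\end{align}
Here $\bV=\bR^3$, $\bS$ denotes the symmetric matrices, and $\Rig$ the rigid displacements. The space $H(\inc)$ consists of the $\psi\in L^2\otimes\bS$ for which $\inc\psi=\curl(\curl\psi)^{\mathsf T}$ is in $L^2$, and $H(\Grad\curl)$ consists of the $L^2$ vector fields with curl in $H^1$. Both complexes are exact on a contractible Lipschitz domain $\Omega\subset\bR^3$; see \cite{AH}. The plainest discretization of the last map on a tetrahedral mesh $\Th$ keeps every piecewise polynomial that the Sobolev space allows:
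\begin{equation}\label{eq:spaces}
\Sigma_k=(\cP_k(\Th)\otimes\bS)\cap H(\Div,\bS),\qquad X_k=(\cP_k(\Th)\cap H^1)\otimes\bV .
\end{equation}
These spaces are paired with discontinuous functions of degree $k-1$. Whether such a pair is stable in low degree is an old question, and most known elements are designed to avoid it.

For elasticity, the tetrahedral elements of Arnold, Awanou and Winther \cite{AAW} and of Hu and Zhang \cite{HZ} use quartics and impose extra continuity at vertices and edges. The latter work implies that $\Sigma_k$ is stable for $k\ge4$, and Gong, Wu and Xu \cite{GWX} showed how to implement $\Sigma_k$ by hybridization. Lower degrees have been reached by splitting every tetrahedron. This is done on Alfeld splits in \cite{Kr,CGGH,GGL,GH}, and on Worsey-Farin splits by Gong, Gopalakrishnan, Guzm\'an and Neilan \cite{GGGN}, whose complex has no extrinsic supersmoothness and has stresses coupled through faces only. On unsplit meshes, the obstructions in low degree are known in the engineering literature as spurious kinematic modes \cite{AM}.

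The Stokes problem has a parallel history. In the plane, $X_k$ is stable for $k\geq4$ on meshes without nearly singular vertices, by the theorem of Scott and Vogelius \cite{SV,GS19}. In space, stability is known on Alfeld and Worsey-Farin splits \cite{Z05,GN,FGNZ}. It is also known on the uniform Freudenthal mesh, for $k\ge6$ by \cite{Z11} and, as conjectured in \cite{FMS}, for $k\ge4$ by \cite{DMYZ,He}. The elements of \cite{N15} apply to general meshes, but need $k\ge6$ and extra smoothness. For $X_k$ itself on unstructured tetrahedral meshes the problem has remained open \cite{N20,FMS}.

In this paper we show that, for almost every mesh, no splitting is needed. Let $k\ge2$ for $\Sigma_k$ and $k\ge4$ for $X_k$.
\begin{enumerate}
\item For every tetrahedral mesh whose vertex positions avoid an algebraic hypersurface, the divergence is onto, and the spaces \eqref{eq:spaces} belong to exact subcomplexes of \eqref{eq:ela} and \eqref{eq:sto} (Theorem~\ref{thm:global}). There are no spurious kinematic modes (Corollary~\ref{cor:hyb}).
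\item Every shape-regular family, quasi-uniform or not, becomes uniformly inf-sup stable once its vertices are moved by an arbitrarily small fixed fraction of the local mesh size. One perturbation serves both problems and all degrees, and it yields local commuting interpolants of optimal order. Boundary vertices need not move, and essential boundary conditions are allowed, if two boundary layers are split (Theorem~\ref{thm:main}).
\item With no-slip conditions and no splitting at all, the Scott-Vogelius pair with its usual pressure space is uniformly stable after such a perturbation, under a mild combinatorial condition at the boundary (Theorem~\ref{thm:noslip}).
\end{enumerate}
The cases of linear stresses and cubic velocities are not settled here, and our constants depend on $k$ and on the size of the perturbation.

Both problems reduce to small linear systems on the link of a vertex, with unknowns attached to the edges that lie in an even number of tetrahedra. The coefficients turn out to be the same for elasticity and for Stokes flow. The role of parity, and these coefficients, are familiar in the plane from the work of Guzm\'an and Scott on cubic velocities \cite{GS18}. In space the unknowns are coupled over an arbitrary triangulated sphere. The main step is to decouple them by sending the neighbors of the vertex to infinity along their rays, at different speeds. The study of generic positions follows the work of Billera \cite{Bi} and of Alfeld, Schumaker and Whiteley \cite{ASW} on $C^1$ splines. For one of the systems we use Whiteley's vertex splitting \cite{Wh}, much as in volume rigidity \cite{BNP}. Moving vertices one at a time to obtain quantitative genericity is an idea from mesh generation; see, e.g., \cite{BDG}.

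Section~\ref{sec:pre} fixes notation and collects identities. Section~\ref{sec:link} introduces the systems on vertex links, and Section~\ref{sec:local} uses them to analyze the divergence on a vertex star. The global complexes are given in Section~\ref{sec:global}, and uniform stability is proved in Section~\ref{sec:stab}. Section~\ref{sec:con} lists what remains open.

\section{Preliminaries}\label{sec:pre}

\subsection{Meshes and spaces}
Let $\Th$ be a conforming tetrahedral mesh of a bounded Lipschitz polyhedral domain $\Omega$. A vertex, edge or face is \emph{interior} if it is not contained in $\partial\Omega$. For a vertex $a$, let $\lambda_a$ be its hat function and $\omega_a$ its star, the union of the tetrahedra containing $a$. The faces opposite to $a$ form its \emph{link}, which is a triangulated sphere if $a$ is interior and a triangulated disc otherwise. We write $\cP_k(\Th)$ for the discontinuous piecewise polynomials of degree at most $k$, and treat two cases together:
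\begin{align*}
&\text{\emph{elastic case}, }k\ge2:&&W_h=\Sigma_k,&&Q_h=\cP_{k-1}(\Th)\otimes\bV,&&\cK=\Rig;\\
&\text{\emph{Stokes case}, }k\ge4:&&W_h=X_k,&&Q_h=\cP_{k-1}(\Th),&&\cK=\bR.
\end{align*}
In both cases $\cK\subset Q_h$. The $L^2$ inner product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$.

\subsection{Geometry of a vertex star}\label{subsec:star}
When working on $\omega_a$ we take $a$ as the origin and identify the link vertices $b,c,\dots$ with their position vectors. We write $b\sim c$ if $[a,b,c]$ is a face. For $T=[a,b,c,d]$ and $F=[a,b,c]$, let
\[
D_T=|\det(b,c,d)|=6|T|,\qquad N_{T,F}=-D_T\nabla\lambda_d|_T=\pm\, b\times c .
\]
Thus $N_{T,F}$ is the outward normal of length $2|F|$. If $F$ is shared with $T'=[a,b,c,e]$, then $d/D_T+e/D_{T'}$ is orthogonal to $b\times c$. Hence there are numbers $A_{bc},A_{cb}$ with
\begin{equation}\label{eq:A}
\frac{d}{D_T}+\frac{e}{D_{T'}}=A_{cb}\,b+A_{bc}\,c,\qquad A_{bc}=\pm\frac{\det(b,d,e)}{D_TD_{T'}} .
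\end{equation}
The second formula follows from the first by taking the dot product with $b\times d$.

A link vertex $b$ is \emph{even} if $[a,b]$ is an interior edge that lies in an even number $m$ of tetrahedra. In that case we number its neighbors $c_1,\dots,c_m$ cyclically so that $\det(b,c_i,c_{i+1})>0$, put $T_i=[a,b,c_i,c_{i+1}]$, and define
\begin{equation}\label{eq:BG}
B_{bc_i}=(-1)^iA_{bc_i},\qquad G_b=\sum_i(-1)^i\nabla\lambda_b|_{T_i}=\sum_i(-1)^i\frac{c_i\times c_{i+1}}{D_{T_i}} .
\end{equation}
The vector $b\times c_i$ points from $T_{i-1}$ into $T_i$. \emph{If $b$ is not even, then $B_{bc}$, and every unknown indexed by $b$ alone, is zero by convention.}

Since $D_{T_i}\nabla(\lambda_a+\lambda_b)|_{T_i}=b\times(c_{i+1}-c_i)$, summation by parts and \eqref{eq:A} give, for even $b$ and any numbers $p_i$,
\begin{subequations}\label{eq:ring}
\begin{align}
\sum_iD_{T_i}\,p_i\nabla(\lambda_a+\lambda_b)|_{T_i}&=\sum_i(p_{i-1}-p_i)\,b\times c_i,\\
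\sum_i(-1)^i\nabla\lambda_a|_{T_i}&=-G_b+\sum_{c\sim b}B_{bc}\,b\times c.
\end{align}
\end{subequations}

\subsection{Piecewise constant symmetric fields}
Let $T$ be a tetrahedron at $a$. Given numbers $\nu_{T,F}$ for its three faces at $a$, and $\tau_{T,d}$ for its three link vertices, set
\begin{equation}\label{eq:sig}
\sigma_T=\frac1{D_T}\sum_{d}\Big(\frac{\nu_{T,F}}{D_T}\,d\otimes d-\tau_{T,d}\,(b\otimes c+c\otimes b)\Big),
\end{equation}
where in each term $T=[a,b,c,d]$ and $F=[a,b,c]$. Then
\begin{equation}\label{eq:trac}
\sigma_TN_{T,F}=\tau_{T,c}\,b+\tau_{T,b}\,c-\nu_{T,F}\,\frac d{D_T},\qquad N_{T,F}\cdot\sigma_TN_{T,F}=\nu_{T,F}.
\end{equation}
Suppose that $\nu_{T,F}=\nu_{T',F}=:\nu_{bc}$ on the two sides of $F$. By \eqref{eq:A} and \eqref{eq:trac}, the traction is continuous across $F$ if and only if
\begin{equation}\label{eq:cont}
\tau_{T,b}+\tau_{T',b}=A_{bc}\nu_{bc},\qquad \tau_{T,c}+\tau_{T',c}=A_{cb}\nu_{bc}.
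\end{equation}
For fixed $b$, the unknowns $\tau_{T,b}$ in the first equation are arranged in a path or a cycle around $[a,b]$. On a path or an odd cycle there is a solution for every $\nu$. If $b$ is even, there is a solution exactly when
\begin{equation}\label{eq:alt}
\sum_{c\sim b}B_{bc}\nu_{bc}=0 .
\end{equation}

\section{Linear systems on vertex links}\label{sec:link}

The geometry enters our analysis through the following conditions, none of which involves $k$.

\begin{definition}\label{def:reg}
The vertex $a$ is \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] $A_{bc}\ne0$ whenever $[a,b,c]$ is an interior face.
\item[(R2)] For $\theta=1$ and for $\theta=-\frac12$, the only solution of
\[
\sum_{c\sim b}(B_{bc}s_b+\theta B_{cb}s_c)\,b\times c=0\qquad\text{for all even }b
\]
is $s=0$.
\item[(R3)] If $s$ and $\tilde s$ satisfy, for all even $b$,
\begin{subequations}
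\begin{align}
\sum_{c\sim b}(B_{bc}s_b-B_{cb}s_c)&=0,\label{eq:R3a}\\
\sum_{c\sim b}\big(B_{bc}(s_b+\tilde s_b)-B_{cb}s_c\big)\,b\times c+(s_b-\tilde s_b)G_b&=0,\label{eq:R3b}
\end{align}
\end{subequations}
then $s=0$.
\item[(R4)] If numbers $q_T$, $T\ni a$, satisfy $\sum_{T\supset[a,b]}q_T\nabla\lambda_b|_T=0$ for all link vertices $b$, then $q=0$.
\end{itemize}
\end{definition}

The next theorem, proved in Appendix~\ref{app}, shows that no combinatorial type of link obstructs these conditions.

\begin{thm}\label{thm:link}
For each combinatorial type of oriented link there is a nonzero polynomial in the coordinates of the link vertices relative to $a$, with rational coefficients, such that $a$ is regular whenever this polynomial does not vanish.
\end{thm}

In particular, $a$ is regular if the coordinates of the vertices of $\omega_a$ are algebraically independent over $\mathbb Q$.

\section{The divergence on vertex stars}\label{sec:local}

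\subsection{Stresses}

\begin{thm}\label{thm:stress}
Let $k\ge2$ and let $a$ satisfy {\rm(R2)}. Suppose $u\in\cP_{k-1}(\Th)\otimes\bV$ and $(\Div\sigma,u)=0$ for all $\sigma\in\Sigma_k$ that vanish outside $\omega_a$. Then $u|_{\omega_a}\in\Rig$, and $u|_{\omega_a}=0$ if $a\in\partial\Omega$.
\end{thm}

\begin{proof}
\textbf{Step 1:} We show that $u$ is piecewise rigid.
On $T\subset\omega_a$ use the bubble of \cite{HZ}, $\sigma=\sum\lambda_b\lambda_c\,(t\cdot\varepsilon(u)t)\,t\otimes t$, where the sum is over all six edges $[b,c]$ of $T$ and $t=c-b$. It has degree $k$ and no traction on $\partial T$. Thus $\sum\int_T\lambda_b\lambda_c(t\cdot\varepsilon(u)t)^2=0$, and $u_T:=u|_T\in\Rig$.

Integration by parts now turns the hypothesis into
\begin{equation}\label{eq:ibp}
\sum_F\frac1{|F|}\int_F\sigma N_{T,F}\cdot(u_T-u_{T'})=0,
\end{equation}
where $u_{T'}=0$ if $F\subset\partial\Omega$. We test with $\lambda_a\lambda_b$ or $\lambda_a^2$ times a field \eqref{eq:sig}. On $F=[a,b,c]$ these two weights have mean values independent of $F$, and their centroids have barycentric coordinates $(2,2,1)/5$ and $(3,1,1)/5$. For the first weight, \eqref{eq:cont} is needed only on the interior faces containing $[a,b]$.

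\textbf{Step 2:} We show that the jump across $F=[a,b,c]$ is normal to $F$.
Take the weight $\lambda_a\lambda_b$ with $\tau_{T,c}=1$, $\tau_{T',c}=-1$ and all other parameters zero. This stress is supported on the tetrahedra containing $F$, and its only nonzero traction is $\lambda_a\lambda_b\,b$ on $F$. So $(u_T-u_{T'})\cdot b$ vanishes at $(2,2,1)/5$. Because the jump is rigid, this component vanishes on the whole line $\lambda_c=1/5$ in $F$. The same argument applies to the other two edges of $F$, with the origin at an endpoint of the edge. The three lines meet in three noncollinear points, at which the tangential part of the jump is zero. Therefore
\[
u_T-u_{T'}=j_{bc}\,N_{T,F}\quad\text{on }F,\qquad j_{bc}\in\cP_1(F),
\]
and $j_{bc}$ does not depend on which side is called $T$.

\textbf{Step 3:} We compute $j_{bc}$.
Take the weight $\lambda_a\lambda_b$ and any $(\nu_{bc})_{c\sim b}$ satisfying \eqref{eq:alt}. The first equation of \eqref{eq:cont} can be solved around $[a,b]$, and the second can be solved face by face. By \eqref{eq:trac} and \eqref{eq:ibp}, $\sum_c\nu_{bc}\,j_{bc}((2,2,1)/5)=0$. Hence there are numbers $s_b$ such that, on every face $[a,b,c]$,
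\[
j_{bc}\big((2,2,1)/5\big)=B_{bc}s_b,\qquad j_{bc}\big((2,1,2)/5\big)=B_{cb}s_c .
\]
With the weight $\lambda_a^2$ we may use any $\nu$ that satisfies \eqref{eq:alt} for all $b$ at once. Hence there are numbers $\hat s_b$ with
\[
j_{bc}\big((3,1,1)/5\big)=B_{bc}\hat s_b+B_{cb}\hat s_c .
\]
Since $j_{bc}$ is affine, it follows that $j_{bc}(a)=B_{bc}y_b+B_{cb}y_c$, where $y=3\hat s-s$.

\textbf{Step 4:} We show that $j_{bc}=0$.
For even $b$, the jumps $u_{T_{i-1}}-u_{T_i}$ add up to zero, so
\begin{equation}\label{eq:close}
\sum_{c\sim b}j_{bc}(z)\,b\times c=0\qquad\text{for }z\in[a,b].
\end{equation}
Taking $z=a$ and using (R2) with $\theta=1$ gives $y=0$. So $j_{bc}(a)=0$, and the first two values in Step~3 give
\[
j_{bc}(b)=\tfrac{10}3\big(B_{bc}s_b-\tfrac12B_{cb}s_c\big).
\]
Taking $z=b$ in \eqref{eq:close} and using (R2) with $\theta=-\frac12$ gives $s=0$, and then $\hat s=0$. Thus the jump vanishes on every face containing $a$, including boundary faces. Rigid displacements that agree on a triangle are equal, which completes the proof.
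\end{proof}

\subsection{Velocities}
We write multi-indices as monomials in the vertices. For example, $\alpha=a^2bc$ has $\alpha_a=2$, $\alpha/b=a^2c$ and $\lambda^\alpha=\lambda_a^2\lambda_b\lambda_c$. For $p\in\cP_{k-1}(\Th)$ and $|\beta|=k-1$ with $\supp\beta\subset T$, let
\[
p_{T,\beta}=\int_Tp\,\lambda^\beta\Big/\int_T\lambda^\beta .
\]
These numbers determine $p|_T$, and they all equal $\kappa$ if $p|_T=\kappa$ is constant. Let $|\alpha|=k$. The Bernstein polynomials of a given degree on $T$ have equal integrals, so $(\Div v,p)=0$ for all $v\in\lambda^\alpha\bV$ if and only if
\begin{equation}\tag{$E_\alpha$}
\sum_{T\supset\supp\alpha}D_T\sum_{i\in\supp\alpha}p_{T,\alpha/i}\,\nabla\lambda_i|_T=0 .
\end{equation}

\begin{thm}\label{thm:vel}
Let $k\ge4$, let $a$ be regular, and suppose that $(E_\alpha)$ holds whenever $\alpha_a\ge1$. Then there is a constant $\kappa$, which is zero if $a\in\partial\Omega$, such that
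\[
p_{T,\beta}=\kappa\qquad\text{for all $T\ni a$ and all $\beta$ with }|\supp\beta|\ge3\text{ or }\beta_a\ge2 .
\]
Consequently, if the hypotheses hold at all four vertices of $T$, then $p|_T=\kappa$.
\end{thm}

\begin{proof}
\textbf{Step 1:} Multi-indices supported on a tetrahedron.
If $\alpha$ involves all four vertices of $T$, then $(E_\alpha)$ says that the four numbers $p_{T,\alpha/i}$ are equal. Any two such $\alpha$ are joined by a chain of such multi-indices in which consecutive members have a common $\alpha/i$. Every $\beta$ with $|\supp\beta|\ge3$ has the form $\alpha/i$. So for all these $\beta$, $p_{T,\beta}$ has one value $p_T$. Put
\[
q_{T,\beta}=D_T(p_{T,\beta}-p_T),
\]
which vanishes unless $\beta$ is supported on an edge or a vertex.

\textbf{Step 2:} Multi-indices supported on a face.
If $\supp\alpha=\{a,b,c\}$, then $(E_\alpha)$ reads
\begin{equation}\label{eq:face}
\sum_{T=[a,b,c,d]}\Big(-D_Tp_T\nabla\lambda_d+\sum_{i\in\{a,b,c\}}q_{T,\alpha/i}\nabla\lambda_i\Big)\Big|_T=0,
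\end{equation}
where the outer sum has two terms, or one for a boundary face. Let $\supp\beta=\{a,b\}$ and $\alpha=\beta c$. As $|\beta|\ge3$, we have $\beta_i\ge2$ for some $i\in\{a,b\}$, and then $q_{T,\alpha/i}=0$. The dot product of \eqref{eq:face} with $c-i$ gives $\sum_Tq_{T,\beta}=0$. Thus $q_{T,\beta}$ alternates in sign around $[a,b]$, and it vanishes unless $b$ is even. For even $b$ write
\[
q_{T_i,a^{k-2}b}=(-1)^is_b,\qquad q_{T_i,a^{k-3}b^2}=(-1)^i\tilde s_b .
\]
On an interior face, the dot product of \eqref{eq:face} with $d/D_T$ gives, by \eqref{eq:A},
\begin{equation}\label{eq:jump}
p_T-p_{T'}=A_{bc}\,q_{T',\alpha/c}+A_{cb}\,q_{T',\alpha/b}\qquad\text{if }\alpha_a\ge2 .
\end{equation}
Take $\alpha=a^{k-2}bc$, and let $T'$ be the tetrahedron into which $b\times c$ points. Since $c\times b$ points out of $T'$, we obtain
\begin{equation}\label{eq:jumps}
p_T-p_{T'}=B_{bc}s_b-B_{cb}s_c .
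\end{equation}

\textbf{Step 3:} We show that $p_T$ does not depend on $T$.
Let $b$ be even. Summing \eqref{eq:jumps} around $[a,b]$ gives \eqref{eq:R3a}. For $\alpha=a^{k-2}b^2$, the equation $(E_\alpha)$ is
\[
\sum_i\Big(D_{T_i}p_{T_i}\nabla(\lambda_a+\lambda_b)+(-1)^i\tilde s_b\nabla\lambda_a+(-1)^is_b\nabla\lambda_b\Big)\Big|_{T_i}=0 .
\]
By \eqref{eq:ring} and \eqref{eq:jumps}, this is \eqref{eq:R3b}. Hence $s=0$ by (R3), and \eqref{eq:jumps} shows that $p_T=\kappa$ on $\omega_a$. If $a\in\partial\Omega$, then \eqref{eq:face} on a boundary face, with $\alpha=a^{k-2}bc$, gives $\kappa=0$.

\textbf{Step 4:} The remaining moments.
Let $\supp\beta=\{a,b\}$ with $\beta_a,\beta_b\ge2$ and $b$ even. Then \eqref{eq:jump} with $\alpha=\beta c$ gives $A_{bc}q_{T',\beta}=0$. So $q_{T,\beta}=0$ around $[a,b]$ by (R1).

Finally take $\alpha=a^{k-1}b$. The function $p-\kappa$ also satisfies $(E_\alpha)$, since either $\kappa=0$ or $\lambda^\alpha$ vanishes on $\partial\Omega$. As $s=0$, this equation becomes $\sum_{T\supset[a,b]}q_{T,a^{k-1}}\nabla\lambda_b|_T=0$. Hence $q_{T,a^{k-1}}=0$ by (R4).

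The last assertion holds because every $\beta$ with $|\supp\beta|\le2$ has an exponent that is at least two.
\end{proof}

\subsection{Alfeld splits}
Near a fixed boundary we will use Alfeld splits, in which a tetrahedron $K$ is divided into four by joining its vertices to an interior point. These need no genericity. The following is essentially known \cite{Z05,GN,CGGH}, and we record the form that we need.

\begin{lemma}\label{lem:alfeld}
Let $\omega$ be one split tetrahedron, or two that share a face. Every $g\in Q_h$ that is supported in $\omega$ and orthogonal to $\cK$ equals $\Div v$ for some $v\in W_h$ supported in $\omega$, with zero traction (elastic case) or zero trace (Stokes case) on $\partial\omega$. If $\omega$ is one split tetrahedron with a face on $\partial\Omega$, and no condition is imposed on that face, then orthogonality to $\cK$ is not needed. Moreover, with $h=\operatorname{diam}\omega$ and $\nabla_h$ the piecewise gradient,
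\begin{equation}\label{eq:loc}
\|v\|+h\|\nabla_hv\|\le Ch\|g\|,
\end{equation}
where $C$ depends only on $k$ and the shape regularity of the subtetrahedra.
\end{lemma}

\begin{proof}
It suffices to give finitely many admissible test fields, depending continuously on the vertices, such that any element of $Q_h$ orthogonal to their divergences lies in $\cK$ on $\omega$, or is zero there in the boundary case. Existence then follows by duality, and \eqref{eq:loc} by scaling and compactness.

In the Stokes case, the fields vanishing on $\partial K$ force $p$ to be constant on $K$, for any interior split point \cite{GN,FGN}. The cubic normal bubble of the common face, or of the free face, does the rest.

In the elastic case, the link of the split point $z$ has no even vertex, so (R2) is vacuous. The fields in the proof of Theorem~\ref{thm:stress} then force $u|_K\in\Rig$. Let $F=[a,b,c]$ be the common or free face, $K=[a,b,c,d]$ and $T=[a,b,c,z]$. By Step~2 of that proof the jump on $F$ is $j_{bc}N_{T,F}$. We have $A_{bz}\ne0$ because $\det(b,c,d)\ne0$. Use the weight $\lambda_a\lambda_b$ with
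\[
\nu_{bc}=1,\quad\nu_{bz}=A_{bc}/A_{bz},\quad\tau_{T,b}=A_{bc},\quad\tau_{T,c}=A_{cb},\quad\tau_{T,z}=A_{zb}\nu_{bz},
\]
and all other parameters zero. This field satisfies \eqref{eq:cont}, and its tractions vanish except on $F$ and $[a,b,z]$. Hence $j_{bc}((2,2,1)/5)=0$. The same holds for the other two edges of $F$, so $j_{bc}=0$.
\end{proof}

\section{Global complexes}\label{sec:global}

We complete \eqref{eq:spaces} to complexes in the same way, imposing only the continuity that conformity requires:
\[
Y_{k+2}=(\cP_{k+2}(\Th)\otimes\bS)\cap H(\inc),\qquad Z_{k+1}=(\cP_{k+1}(\Th)\otimes\bV)\cap H(\Grad\curl).
\]

\begin{thm}\label{thm:global}
Suppose that all vertices of $\Th$ are regular. For a given connectivity, this is so for all vertex positions outside an algebraic hypersurface. Then $\Div W_h=Q_h$ in both cases. If $\Omega$ is contractible, the sequences
\begin{align}
&\Rig\xrightarrow{\subset}X_{k+3}\xrightarrow{\varepsilon}Y_{k+2}\xrightarrow{\inc}\Sigma_k\xrightarrow{\Div}\cP_{k-1}(\Th)\otimes\bV\to0&&(k\ge2),\label{eq:dela}\\
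&\bR\xrightarrow{\subset}\cP_{k+2}(\Th)\cap H^1\xrightarrow{\Grad}Z_{k+1}\xrightarrow{\curl}X_k\xrightarrow{\Div}\cP_{k-1}(\Th)\to0&&(k\ge4)\label{eq:dsto}
\end{align}
are exact.
\end{thm}

\begin{proof}
The hypersurface is the zero set of the product, over all vertices, of the polynomials in Theorem~\ref{thm:link}. By Theorems~\ref{thm:stress} and~\ref{thm:vel}, an element of $Q_h$ orthogonal to $\Div W_h$ belongs to $\cK$ on every star and vanishes on the stars of boundary vertices. Neighboring stars share a tetrahedron, so it is zero. Thus $\Div W_h=Q_h$.

The rest holds on any mesh. The de Rham complex of full piecewise polynomial spaces in $H^1$, $H(\curl)$, $H(\Div)$ and $L^2$, with degrees decreasing by one, is exact \cite{AFW}. This gives \eqref{eq:dsto} at once.

For \eqref{eq:dela} we use the Bernstein-Gelfand-Gelfand argument \cite{AH,GGGN}. Let $\Xi M=M^{\mathsf T}-\operatorname{tr}(M)I$, and let $\vskw M$ be the axial vector of the skew part of $M$. In the sense of distributions,
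\begin{equation}\label{eq:bgg}
\Div\Xi=2\vskw\curl,\qquad\curl\Xi^{-1}\curl=\inc\sym .
\end{equation}
If $\sigma\in\Sigma_k$ is divergence free, then $\sigma=\curl\phi$ with $\phi$ piecewise of degree $k+1$. Since $\sigma$ is symmetric, $\Div\Xi\phi=0$, so $\Xi\phi=\curl\psi$ with $\psi$ piecewise of degree $k+2$. Hence $\sigma=\inc\sym\psi$, and $\sym\psi\in Y_{k+2}$.

If $\psi\in Y_{k+2}$ and $\inc\psi=0$, then $\psi=\varepsilon(v)$ with $v\in H^1\otimes\bV$ by \eqref{eq:ela}. The second derivatives of $v$ are combinations of first derivatives of $\psi$, so $v\in X_{k+3}$.
\end{proof}

The stress space can be hybridized with multipliers on faces alone, and these multipliers are uniquely determined.

\begin{cor}\label{cor:hyb}
If all vertices are regular and $k\ge2$, the traction jumps map $\cP_k(\Th)\otimes\bS$ onto the product of the spaces $\cP_k(F)\otimes\bV$ over the interior faces. If there are $n_T$ tetrahedra and $n_F$ interior faces, then
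\[
\dim\Sigma_k=6\binom{k+3}3n_T-3\binom{k+2}2n_F .
\]
\end{cor}

\begin{proof}
It suffices to show that the fields \eqref{eq:sig} have arbitrary jumps on the interior faces at a vertex $a$, since we can multiply them by any $\lambda^\alpha$ with $\alpha_a\ge1$. Let vectors $z_{bc}$, attached to these faces, annihilate all such jumps, and put $z_{bc}=0$ on boundary faces. By \eqref{eq:trac}, for each $T=[a,b,c,d]$,
\[
z_{bc}\cdot d=0,\qquad z_{bc}\cdot c+z_{bd}\cdot d=0 .
\]
So $z_{bc_i}\cdot c_i=(-1)^is_b$ for even $b$, and $z_{bc}\cdot c=0$ for other $b$. The dot product of \eqref{eq:A} with $z_{bc}$ gives $B_{bc}s_b+B_{cb}s_c=0$. By (R2), $s=0$, and hence $z=0$.
\end{proof}

\begin{remark}\label{rem:sharp}
In the Stokes case, genericity cannot be dropped in any degree. If the four faces around an interior edge lie in two planes, the alternating sum of the traces of $\Div v$ vanishes on that edge. Also, the theorem is false for $k\le2$. A triangulated ball with $n$ vertices has $\dim X_1=3n$ and, by Euler's formula, $\dim X_2\le3n_T+9n$. These are less than $n_T$ and $4n_T$ once $n_T>9n$, which holds for suitable triangulations of cyclic polytopes and for all their perturbations.
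\end{remark}

\section{Commuting interpolants and uniform stability}\label{sec:stab}

Let $\{\Th\}$ be a shape-regular family of meshes of $\Omega$, with shape constant $\gamma$. Let $h_a$ be the length of the shortest edge at $a$, and let $h_T$ and $h_F$ denote diameters. We consider two settings, where $\Gamma$ is the part of the boundary that carries an essential condition.
\begin{itemize}
\item[(A)] No tetrahedron is split, every vertex may move, and $\Gamma=\emptyset$.
\item[(B)] A tetrahedron is split at its barycenter if one of its vertices lies on $\partial\Omega$ or is joined to $\partial\Omega$ by an edge. Only interior vertices, including the barycenters, may move. Either $\Gamma=\emptyset$ or $\Gamma=\partial\Omega$.
\end{itemize}
An \emph{$\eta$-perturbation} displaces each movable vertex $a$ by at most $\eta h_a$. For $\eta\le\eta_0(\gamma,\Omega)$ it gives a uniformly shape-regular mesh of a domain $\Phi(\Omega)$, where $\Phi$ is a piecewise affine homeomorphism with $|\nabla\Phi-I|\le C\eta$. In setting (B) the domain is unchanged. For quasi-uniform meshes, the fraction of tetrahedra that are split in (B) is $O(h)$.

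From now on all spaces refer to the perturbed mesh. Let $W_h^\Gamma\subset W_h$ consist of the fields with zero traction (elastic case) or zero trace (Stokes case) on $\Gamma$. Let $H^1_\Gamma$ be the $H^1$ fields that vanish on $\Gamma$, with values in $\bS$ or $\bV$ respectively. Let $Q_h^\Gamma=Q_h$ if $\Gamma=\emptyset$, and $Q_h^\Gamma=Q_h\cap\cK^\perp$ otherwise. Finally, $P$ is the $L^2$ projection onto $Q_h$.

\begin{thm}\label{thm:main}
Let $0<\eta\le\eta_0$. In either setting, each mesh has an $\eta$-perturbation for which the following holds, in the elastic case for all $k\ge2$ and in the Stokes case for all $k\ge4$. There is a linear map $\Pi:H^1_\Gamma\to W_h^\Gamma$ such that
\begin{subequations}
\begin{align}
\Div\Pi w&=P\Div w,\label{eq:comm}\\
\|w-\Pi w\|_{L^2(T)}+h_T|w-\Pi w|_{H^1(T)}&\le Ch_T^m|w|_{H^m(\omega_T)},\qquad1\le m\le k+1,\label{eq:approx}
\end{align}
\end{subequations}
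where $\omega_T$ consists of a fixed number of layers of elements around $T$. Moreover,
\begin{equation}\label{eq:infsup}
\inf_{0\neq p\in Q_h^\Gamma}\ \sup_{0\neq v\in W_h^\Gamma}\frac{(\Div v,p)}{(\|v\|+\|\nabla_hv\|)\,\|p\|}\ge\frac1C .
\end{equation}
The constant $C$ depends only on $\Omega$, $\gamma$, $\eta$ and $k$.
\end{thm}

\begin{proof}
For a face $F\not\subset\Gamma$, let $\omega_F$ be the union of the one or two tetrahedra containing it. Let $Q_F$ consist of the $g\in Q_h$ that are supported in $\omega_F$ and, if $F$ is interior, orthogonal to $\cK$. Steps 1--3 choose the perturbation so that
\begin{equation}\label{eq:claim}
\begin{gathered}
\text{each $g\in Q_F$ equals $\Div v$ for some $v\in W_h^\Gamma$ that satisfies \eqref{eq:loc} with $h=h_F$}\\
\text{and is supported within a fixed number of layers of $F$.}
\end{gathered}
\end{equation}
If $\omega_F$ lies in split tetrahedra, this is Lemma~\ref{lem:alfeld}. For any other $F$, let $U_F$ be the union of the stars of the vertices of the unsplit tetrahedra in $\omega_F$. All vertices of $U_F$ are movable. In setting (B), $U_F$ does not meet $\partial\Omega$, and it contains any split tetrahedron that has $F$ as a face.

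\textbf{Step 1:} Generic solvability.
Suppose that the vertex coordinates of $U_F$ are algebraically independent; such positions are dense. Let $p\in Q_h$ be orthogonal to the divergences of all fields in $W_h$ supported in $U_F$. Apply Theorems~\ref{thm:link}, \ref{thm:stress} and~\ref{thm:vel}, together with Lemma~\ref{lem:alfeld} on a split neighbor. They give $p|_{\omega_F}\in\cK$, and $p|_{\omega_F}=0$ if $F$ is a boundary face. So $p\perp Q_F$. By duality, every $g\in Q_F$ is the divergence of a field in $W_h$ supported in $U_F$.

\textbf{Step 2:} A common denominator.
Translate and scale $U_F$ so that the unperturbed face $F$ has a vertex at the origin and diameter one. Let $y$ be the list of perturbed vertex coordinates, which stays in a bounded set. Let $g_j$ be the $L^2$ projections onto $Q_F$ of the Bernstein basis functions on $\omega_F$.

Conformity and the equation $\Div v_j=g_j$ form a linear system for the Bernstein coefficients of a field $v_j$ supported in $U_F$. Its entries lie in $\mathbb Q(y)$, and their denominators do not vanish on nondegenerate patches. By Step~1 it is solvable at an algebraically independent point, and hence over $\mathbb Q(y)$. So there is a nonzero polynomial $\Delta_{F,k}$ such that, wherever $\Delta_{F,k}(y)\ne0$, there are solutions $v_j$ whose coefficients are fixed polynomials divided by $\Delta_{F,k}(y)$. Taking a product, we use the same polynomial for the elastic and Stokes cases.

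This polynomial depends only on $k$ and on the combinatorial type of the oriented patch, with $F$ and its boundary faces marked. By shape regularity there are finitely many types. Thus \eqref{eq:claim} follows if we can arrange that
\begin{equation}\label{eq:Delta}
|\Delta_{F,k}(y)|\ge\delta_k>0\qquad\text{for all $F$ and $k$},
\end{equation}
with $\delta_k$ independent of the mesh.

\textbf{Step 3:} Choice of the perturbation.
Each movable vertex $a$ may be placed in a closed ball $B_a$ of radius $\eta h_a$. There is $N=N(\gamma)$ such that each patch has at most $N$ vertices and each vertex lies in at most $N$ patches. We place the vertices one at a time. At any stage, let $M_{F,k}$ be the maximum of $|\Delta_{F,k}|$ as the vertices not yet placed range over their balls. Initially $M_{F,k}\ge\mu_k>0$ uniformly, by compactness, because the scaled balls have bounded centers and radii at least $c\eta$.

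Consider the placement of $a$. For each $k$ and each patch containing $a$, freeze the other unplaced vertices at a maximizer. This leaves a polynomial on $B_a$ whose maximum modulus is $M_{F,k}$ and whose degree is bounded in terms of $k$ and $\gamma$. By the Remez inequality \cite{BG}, a nonzero polynomial $f$ of degree at most $n$ on a ball $B\subset\bR^3$ satisfies
\[
\big|\{x\in B:|f(x)|<\rho\max_B|f|\}\big|\le C\rho^{1/n}|B| .
\]
Choose $\rho_k\in(0,1)$ so that the right side is at most $2^{-k}|B|/N$. The exceptional sets, over all $k\ge2$ and all patches containing $a$, cover at most half of $B_a$. Place $a$ outside them. Each $M_{F,k}$ is then at least $\rho_k$ times its previous value. It changes at most $N$ times, so \eqref{eq:Delta} holds in the end with $\delta_k=\rho_k^N\mu_k$.

\textbf{Step 4:} Construction of $\Pi$.
Let $I$ be the componentwise Scott-Zhang interpolant \cite{SZ} of degree $k$, chosen to preserve zero values on $\Gamma$. Then $Iw\in W_h^\Gamma$. Put
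\[
g_a=P\Div\big(\lambda_a(w-Iw)\big),\qquad\text{so that}\quad\sum_ag_a=P\Div w-\Div Iw .
\]
The function $g_a$ is supported in $\omega_a$. If $a$ is interior or $\Gamma=\partial\Omega$, then $\lambda_a(w-Iw)$ vanishes on $\partial\omega_a$, and $g_a\perp\cK$.

Choose a spanning tree of the tetrahedra of $\omega_a$, joined through faces. If $a$ is a boundary vertex, let the root have a boundary face. Let $T$ be a leaf with parent $T'$ and common face $F$. There is a unique element of $Q_F$ that equals $g_a$ on $T$ and belongs to $\cK$ on $T'$. Subtract it, remove $T$, and repeat. What is left on the root is orthogonal to $\cK$, or else the root has a face on the boundary and $\Gamma=\emptyset$. In either case it lies in some $Q_F$. We have thus written, linearly in $w$,
\begin{equation}\label{eq:split}
g_a=\sum_{F\subset\omega_a}g_{a,F},\qquad g_{a,F}\in Q_F,\qquad\|g_{a,F}\|\le C\|g_a\| .
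\end{equation}
Let $v_{a,F}$ be given by \eqref{eq:claim}, chosen linearly in $g_{a,F}$, and set $\Pi w=Iw+\sum v_{a,F}$. Then \eqref{eq:comm} holds. Since
\[
h_a\|g_a\|\le C\big(\|w-Iw\|_{L^2(\omega_a)}+h_a|w-Iw|_{H^1(\omega_a)}\big),
\]
the estimate \eqref{eq:approx} follows from \eqref{eq:loc} and the corresponding estimate for $I$.

\textbf{Step 5:} The inf-sup condition.
Given $p\in Q_h^\Gamma$, it suffices to find $w\in H^1_\Gamma$ with $\Div w=p$ and $\|w\|_{H^1}\le C\|p\|$, and then to take $v=\Pi w$.

Let $\Gamma=\partial\Omega$. Bogovski\u\i's operator is a right inverse of the divergence on functions of mean zero, bounded from $L^2$ to $H^1_0$ and from $H^1_0$ to $H^2_0$ \cite{CM}. This settles the Stokes case. In the elastic case it gives a matrix field $w_0\in H^1_0$ with $\Div w_0=p$. Since $p\perp\Rig$, the field $\vskw w_0$ has mean zero, so $2\vskw w_0=\Div\phi$ with $\phi\in H^2_0$. By \eqref{eq:bgg}, $w=w_0-\curl\Xi^{-1}\phi$ is symmetric, and it has the required properties.

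If $\Gamma=\emptyset$, extend $p$ boundedly to a fixed larger ball so that the extension is orthogonal to $\cK$, apply the same construction there, and restrict.
\end{proof}

\begin{remark}
Optimal error estimates in setting (B) follow in the usual way from \eqref{eq:comm}. The Scott-Vogelius velocity $u_h$ is the best divergence-free approximation of $u$ in $X_k\cap H^1_0$, so $|u-u_h|_{H^1}\le|u-\Pi u|_{H^1}\le Ch^k|u|_{H^{k+1}}$, independently of the pressure. For a clamped body, the Hellinger-Reissner stress $\sigma_h$ satisfies $\Div(\Pi\sigma-\sigma_h)=0$. Its error in the compliance norm is therefore at most that of $\Pi\sigma$, which is $O(h^{k+1})$.
\end{remark}

With no-slip conditions and no splitting, $\Div v$ may satisfy constraints at the boundary for every position of the vertices. As in the plane, the pressure space is then taken to be $\Div\mathring X_k$, where $\mathring X_k=X_k\cap(H^1_0\otimes\bV)$.

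\begin{thm}\label{thm:noslip}
Suppose that every interior edge, interior face and tetrahedron of $\Th$ has an interior vertex. Then the $\eta$-perturbation in setting {\rm(A)} can be chosen so that, in addition, for all $k\ge4$ every $g\in\Div\mathring X_k$ equals $\Div v$ for some $v\in\mathring X_k$ with $\|v\|_{H^1}\le C\|g\|$. Again $C$ depends only on $\Omega$, $\gamma$, $\eta$ and $k$.
\end{thm}

\begin{proof}
\textbf{Step 1:} The constraints at the boundary are local.
Call a pair $(T,\beta)$ \emph{determined} if $|\supp\beta|\ge3$, or if $\beta_a\ge2$ for some interior vertex $a$. The other pairs fall into disjoint \emph{blocks}. Each boundary vertex $a$ has one block, formed by the pairs with $\beta=a^{k-1}$ or $\beta=a^{k-2}b$ for some $b$. Each $\beta=a^ib^j$ with $i,j\ge2$ and $a,b\in\partial\Omega$ has a block of its own.

The space $\mathring X_k$ is spanned by the $\lambda^\alpha\bV$ with $\lambda^\alpha=0$ on the boundary. Each corresponding equation $(E_\alpha)$ involves at most one block:
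\begin{itemize}
\item For $\alpha$ supported on a tetrahedron or at an interior vertex, it involves none.
\item For $\alpha$ supported on a face, $\alpha/i$ is determined unless $\alpha_i=1$. If two exponents equal one, then $\alpha=a^{k-2}bc$ and only the block of $a$ can occur. Otherwise at most one $\beta$ is undetermined.
\item For $\alpha$ supported on an edge $[a,b]$ with $b$ interior, an undetermined $\beta$ has $\beta_b\le1$ and belongs to the block of $a$.
\end{itemize}
For a block $\cB$, let $N_\cB$ be the space of $p\in Q_h$ whose moments vanish outside $\cB$ and satisfy those of these equations that involve $\cB$. Then $N_\cB\perp\Div\mathring X_k$.

\textbf{Step 2:} A local projection.
Let $S_\cB$ be the span of the functions $\lambda^\beta|_T$ with $(T,\beta)\in\cB$. For $g\in Q_h$, let $g_\cB\in S_\cB$ be the corresponding part of its Bernstein expansion, and let $R_\cB$ be the $L^2$ projection onto $S_\cB\cap N_\cB^\perp$. Fix a multiple $\varphi_\cB$, with integral one, of some $\lambda^\beta|_T$, where $(T,\beta)$ is determined and $T$ occurs in $\cB$. Define
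\[
Rg=g+\sum_\cB\Big(R_\cB g_\cB-g_\cB-\varphi_\cB\int(R_\cB g_\cB-g_\cB)\Big).
\]
This map is linear and local, preserves integrals, and is the identity on $\Div\mathring X_k$. Moreover $Rg\perp N_\cB$ for all $\cB$.

\textbf{Step 3:} Local solvability.
Let $F$ be interior and $g\in Q_F$, and suppose the coordinates are algebraically independent. Let $p$ be orthogonal to the divergences of the fields in $\mathring X_k$ supported within a sufficiently large fixed number of layers of $F$. Apply Theorem~\ref{thm:vel} at the interior vertices, recalling that every interior face contains one. It shows that the determined moments of $p$ have one value $\kappa$ on the support of $Rg$ and in all equations of the blocks that meet this support. By Step~1, the moments of $p-\kappa$ in each such block define an element of $N_\cB$. Hence $(Rg,p)=(Rg,p-\kappa)=0$. By duality, $Rg$ is the divergence of a field in $\mathring X_k$ supported near $F$.

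The space $N_\cB$ is the kernel of a matrix over $\mathbb Q(y)$. Fix a nonzero minor whose order is the generic rank. Wherever it does not vanish, $R_\cB$ is given by one rational formula. We may therefore repeat Steps 2 and 3 of the previous proof with $Rg_j$ in place of $g_j$, adding these minors and the new denominators to the list of polynomials. As a result, for $g\in Q_F$ we have $Rg=\Div v$ with a locally supported $v\in\mathring X_k$ that satisfies \eqref{eq:loc}.

\textbf{Step 4:} Conclusion.
Let $g\in\Div\mathring X_k$. There is $w\in H^1_0(\Phi(\Omega))\otimes\bV$ with $\Div w=g$ and $\|w\|_{H^1}\le C\|g\|$. Indeed, Bogovski\u\i's operator on $\Omega$, transported by $\Phi$ after subtracting mean values, is a right inverse up to an error of norm $C\eta$. A Neumann series removes this error if $\eta_0$ is small. As in \eqref{eq:split}, write $g-\Div Iw=\sum g_{a,F}$ with $Iw\in\mathring X_k$ and all $F$ interior. Solve $\Div v_{a,F}=Rg_{a,F}$ by Step~3, and put $v=Iw+\sum v_{a,F}$. Then $\|v\|_{H^1}\le C\|g\|$ and
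\[
\Div v=\Div Iw+R(g-\Div Iw)=g.\qedhere
\]
\end{proof}

\section{Conclusions}\label{sec:con}
For stresses of degree at least two and velocities of degree at least four, the obstructions to exactness on tetrahedral meshes are geometric coincidences. A small displacement of the vertices removes them uniformly in the mesh size. Whether a given mesh avoids them can be tested vertex by vertex with the sufficient conditions of Definition~\ref{def:reg}.

In view of Remark~\ref{rem:sharp}, one degree is left undecided in each problem: linear stresses, which are available on the splits of \cite{Kr,GGGN}, and cubic velocities. It would also be useful to have sharp bounds for the constants in terms of $\eta$ and $k$, and an efficient way to compute a good perturbation.

\appendix
\section{Proof of Theorem \ref{thm:link}}\label{app}

Regard the link vertices as indeterminate vectors, and each $D_T$ as the polynomial $\pm\det(b,c,d)$, with the sign given by the orientation. The coefficients in Definition~\ref{def:reg} are then rational functions over $\mathbb Q$. By \eqref{eq:A}, $A_{bc}$ is a nonzero rational function, which deals with (R1).

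A matrix of rational functions that is injective at one point has a nonzero maximal minor. For each of (R2)--(R4) it therefore suffices to find one choice of vectors for which the system, or a subsystem containing the unknowns in question, has only the zero solution. These vectors need not form a geometric star. The required polynomial is the product of the numerators of the resulting minors and of the $A_{bc}$.

\textbf{Step 1:} A degeneration.
Order the link vertices as follows. If some vertex is not even, put it first. Otherwise, begin with the three vertices of a triangle. Continue so that every later vertex has an earlier neighbor. Let $r$ be the first vertex, and let $b^-$ denote the earliest neighbor of $b$. Then $b^-$ precedes $b$ unless $b=r$.

Fix vectors with algebraically independent coordinates; below, $B_{bc}$ and $G_r$ are evaluated at these vectors. Replace each $b$ by $t_bb$, where $t_b=L^{j-1}$ if $b$ is the $j$th vertex. By \eqref{eq:A} and \eqref{eq:BG},
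\[
B_{bc}\ \text{ becomes }\ t_b^{-1}t_c^{-2}B_{bc},\qquad G_r\ \text{ is unchanged}.
\]
Substitute $s_b=\xi_b/t_b$. We will form combinations of the equations that converge as $L\to\infty$. If the limiting equations have only the zero solution, then so does the original system for large $L$.

\textbf{Step 2:} Condition (R2).
After multiplication by $t_b$, the equation at an even vertex $b$ is
\[
\sum_{c\sim b}t_c^{-1}(B_{bc}\xi_b+\theta B_{cb}\xi_c)\,b\times c=0 .
\]
Multiplying by $t_{b^-}$ isolates the term $c=b^-$ in the limit. Taking the dot product with $b^-$ instead removes that term, and rescaling then isolates the second earliest neighbor. So in the limit
\begin{equation}\label{eq:lim}
B_{bc}\xi_b+\theta B_{cb}\xi_c=0\qquad\text{for the two earliest neighbors $c$ of $b$}.
\end{equation}
As $B_{bc}\ne0$ for even $b$, induction along the order gives $\xi=0$ once $\xi_r=0$. This holds by convention if $r$ is not even.

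Otherwise all vertices are even, and the first three, $b_1=r,b_2,b_3$, form a triangle. Each has the other two as its earliest neighbors. Following \eqref{eq:lim} around the triangle gives
\[
(1+\theta^3\varrho)\,\xi_r=0,\qquad\varrho=\frac{B_{b_2b_1}}{B_{b_1b_2}}\,\frac{B_{b_3b_2}}{B_{b_2b_3}}\,\frac{B_{b_1b_3}}{B_{b_3b_1}} .
\]
Let $e_i$ be the link vertex across the side of the triangle opposite to $b_i$. These three vertices are distinct, since otherwise some $b_i$ would have exactly three neighbors. By \eqref{eq:A}, the first factor of $\varrho$ is $\pm\det(b_2,b_3,e_3)/\det(b_1,b_3,e_3)$, and the other two factors do not involve $e_3$. So $\varrho$ is a nonconstant rational function, and $1+\theta^3\varrho\ne0$ by algebraic independence. Hence $\xi_r=0$.

\textbf{Step 3:} Condition (R3).
We use all the equations \eqref{eq:R3a} and, if $r$ is even, equation \eqref{eq:R3b} at $r$. The unknowns are the $s_b$ and, in that case, $\tilde s_r$. After multiplication by $t_b^2$, equation \eqref{eq:R3a} is $\sum_ct_c^{-2}(B_{bc}\xi_b-B_{cb}\xi_c)=0$. Its rescaled limit is
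\begin{equation}\label{eq:lim3}
B_{bc}\xi_b=B_{cb}\xi_c\qquad\text{for }c=b^- .
\end{equation}
Again it suffices to prove $\xi_r=0$, and we may assume that $r$ is even. Since $t_r=1$, equation \eqref{eq:R3b} at $r$ is
\[
\sum_{c\sim r}t_c^{-1}\big(B_{rc}(\xi_r+\tilde s_r)-B_{cr}\xi_c\big)\,r\times c+(\xi_r-\tilde s_r)G_r=0 .
\]
Its limit is $(\xi_r-\tilde s_r)G_r=0$. We may also take its cross product with $G_r$, multiply by $t_{r^-}$, and then pass to the limit. Since $G_r\cdot r=\sum_i(-1)^i=0$, this gives
\[
\big(B_{rc}(\xi_r+\tilde s_r)-B_{cr}\xi_c\big)\,(c\cdot G_r)=0\qquad\text{for }c=r^- .
\]
Number the neighbors of $r$ so that $c_1=r^-$. Then
\[
c_1\cdot G_r=\pm\sum_i(-1)^i\frac{\det(c_1,c_i,c_{i+1})}{\det(r,c_i,c_{i+1})} .
\]
The irreducible polynomial $\det(r,c_2,c_3)$ is the denominator of exactly one term, and it does not divide that term's numerator. So $c_1\cdot G_r\ne0$. The two limiting equations now give $\tilde s_r=\xi_r$ and $2B_{rc_1}\xi_r=B_{c_1r}\xi_{c_1}$. Comparing with \eqref{eq:lim3} for $b=r$ yields $B_{rc_1}\xi_r=0$. Hence $\xi=0$ and $\tilde s_r=0$.

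\textbf{Step 4:} Condition (R4).
For $T=[a,b,c,d]$, the vector $D_T\nabla\lambda_b|_T$ is the gradient of the polynomial $D_T$ with respect to $b$. So (R4) says that the differentials of the determinants $\det(b,c,d)$, one for each link triangle, are linearly independent. A triangulated disc extends to a triangulated sphere by coning off its boundary, so it is enough to treat spheres. We use induction on the number of vertices.

If there are four vertices, the gradients with respect to $b$ of the three determinants involving $b$ are $\pm c\times d$, $\pm d\times e$ and $\pm e\times c$. These are generically independent, which proves the claim.

If there are more, then by a classical lemma of Steinitz (see \cite{Wh}) there is an edge $[b,\hat b]$ whose endpoints have exactly two common neighbors $c,\hat c$, and contracting it gives a smaller triangulated sphere. Put $\hat b=b$ and take the vectors otherwise generic. Consider a linear relation among the differentials at this point, and restrict it to variations that keep $\hat b=b$. The determinants $\det(b,\hat b,c)$ and $\det(b,\hat b,\hat c)$ vanish identically under these variations, and the others become the determinants of the smaller sphere. By induction, their coefficients are zero. The gradients of the two remaining determinants with respect to $b$ alone are $b\times c$ and $b\times\hat c$. These are independent, so the last two coefficients vanish as well. \qed

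\end{document}
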